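# Tensor products of pure C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the question whether the minimal tensor product $A\otimes B$ is pure whenever $A$ is. In general it is not, even when both factors are pure and one is simple, and the same holds for pure infiniteness. It is pure whenever $B$ is exact and the quasitraces of $A$ are traces, with no assumption of simplicity, finiteness or nuclearity. For $B$ of type I, no condition on quasitraces is needed.

## 1. Introduction

Following Winter [W], a C\*-algebra is *pure* if its Cuntz semigroup has two properties:

- *Almost unperforation:* $(k+1)x\le ky$ implies $x\le y$.
- *Almost divisibility:* for $x'\ll x$ and $n\ge1$ there is $u$ with $nu\le x$ and $x'\le(n+1)u$.

Examples are $\mathcal Z$-stable algebras, purely infinite algebras and II$_1$ factors. Throughout, $\otimes$ is the minimal tensor product. Seth and Vilalta [SV] record the following question, raised at several conferences.

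> Is $A\otimes B$ pure whenever $A$ is pure?

The best previous results are these.

- Seth and Vilalta [SV] give a positive answer when $B$ is unital, separable and approximately subhomogeneous (ASH), provided $A$ is simple or all its quotients are stably finite.
- Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert [GJKPR] treat selfless $A$ and unital, simple, exact, monotracial $B$. Gould and Robert [GR] obtain further pure tensor products from selflessness hypotheses.
- If $A$ is purely infinite and $B$ is exact, then $A\otimes B$ is purely infinite, by Kirchberg–Sierakowski [KS] together with the preprint [O1].
- For separable nuclear $A$, a positive answer follows from the $\mathcal Z$-stability theorem of the preprint [O2].

We prove three theorems. Traces and 2-quasitraces are lower semicontinuous and $[0,\infty]$-valued.

**Theorem A.** *Let $A$ be a pure C\*-algebra on which every 2-quasitrace is a trace. Then $A\otimes B$ is pure for every exact C\*-algebra $B$.*

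The hypothesis on quasitraces is automatic for exact $A$ [H, BK]. So among exact C\*-algebras the answer is always yes.

**Theorem B.** *There are separable unital pure C\*-algebras $A$ and $B$, with $A$ simple, such that $A\otimes B$ has a representation whose image contains a nonzero compact operator. One can take $A$ and $B$ both stably finite, or both purely infinite. In particular, $A\otimes B$ and $A\otimes C^*(\mathbb F_\infty)$ are neither pure nor purely infinite.*

This answers the question negatively, along with its analogue for the purely infinite algebras of Kirchberg and Rørdam [KR]. The purely infinite example shows that exactness cannot be dropped from Theorem A.

**Theorem C.** *If $A$ is any pure C\*-algebra and $B$ is an inductive limit of type I algebras, then $A\otimes B$ is pure. In particular, $C_0(X,A)$ is always pure.*

We do not decide whether the quasitrace hypothesis can be removed from Theorem A for all exact $B$.

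**Method.** In computing $\mathrm{Cu}(C_0(X,A))$, Tikuisis [T] showed that regularity of $A$ overrides arbitrary irregularity of $X$. His key step [T, Lemma 4.3(iii)] turns a strict inequality into a *spare summand*. Regularity of $A$ then lets this summand absorb the error caused by the other factor.

We pursue the same theme with a noncommutative second factor, and our argument resembles this step. Section 4 constructs the spare summand. Sections 5–7 prove comparison up to a tracially negligible error, assembling pointwise data by Riesz interpolation, which also appears in [T]. Section 8 absorbs the error. Borrowed ideas are credited where they are used.

## 2. Conventions and quoted facts

Ideals are closed, and $\omega$ is a free ultrafilter on $\mathbb N$. We write $\mathrm{Her}(a)=\overline{aAa}$, and $d_\tau$ for the dimension function of $\tau$. The notation $a\lhd b$ means that $a,b$ are positive contractions with $ba=a$.

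**(F1)** Pureness passes to hereditary subalgebras, quotients and inductive limits, and from a full hereditary subalgebra to the whole algebra. It is preserved by extensions [PTV], so finite sums of pure ideals are pure. It also passes from $A$ to $\ell^\infty(A)$. Indeed, both axioms can be checked coordinatewise, because $a_n\precsim(b_n-\delta)_+$ for all $n$ implies $(a_n)\precsim(b_n)$.

**(F2)** (Rørdam's lemma.) If $\|a-b\|<\varepsilon$, then $(a-\varepsilon)_+\precsim b$. If $a\precsim b$ and $0\le e\in\mathrm{Her}((a-\varepsilon)_+)$, then $e=v^*v$ for some $v$ with $vv^*\in\mathrm{Her}(b)$.

**(F3)** The functionals on $\mathrm{Cu}(A)$ are the $d_\tau$ for 2-quasitraces $\tau$. Suppose $A$ is pure. If $\gamma<1$ and $d_\tau(x)\le\gamma d_\tau(y)$ for all such $\tau$, then $x\le y$ [ERS]. For every class $x$ and real $t>0$ there is a class $tx$ with $d_\tau(tx)=t\,d_\tau(x)$ for all $\tau$ [APT, §7.3].

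**(F4)** If $x+z\le y$, $x'\ll x$ and $z'\ll z$, there is $c\ge z'$ with $x'+c\le y\le x+c$ [APT, axiom (O5)]. For an ideal $J$, the images of $x,y$ in $\mathrm{Cu}(A/J)$ satisfy $x\le y$ if and only if $x\le y+w$ for some $w\in\mathrm{Cu}(J)$ [APT, §5.1].

**(F5)** Suppose $a,b\ge0$ and $\sigma(a)\le\sigma(b)$ for all traces $\sigma$. Then there are finite families $(z_l)$ with $\sum z_lz_l^*\le b$, and with $\sum z_l^*z_l\le a$ arbitrarily close to $a$ [Ro].

**(F6)** If $B$ is exact, every ideal of $A\otimes B$ is generated by elementary tensors. Every primitive ideal has the form $P_1\otimes B+A\otimes P_2$, with quotient $(A/P_1)\otimes(B/P_2)$ [BK, 2.16–2.17]. In any minimal tensor product, each nonzero positive element Cuntz dominates a nonzero positive elementary tensor (Kirchberg's slice lemma [Rø, 4.1.9]).

**(F7)** An ideal generated by positive elements $c_\alpha$ has an approximate unit of contractions that are finite sums $\sum_j r_j^*c_{\alpha_j}^2r_j$.

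## 3. Proof of Theorem B

Let $R$ be an injective factor with separable predual. Let $\mathcal I\subset\ell^\infty(R)$ be the hereditary subalgebra of sequences tending $*$-strongly to $0$ along $\omega$. Let $\mathcal N$ be its idealizer, so that $R^\omega=\mathcal N/\mathcal I$.

We need a full noninjective factor $M\subset R^\omega$ with a faithful normal conditional expectation, and an injective subfactor $C\subset R$ whose constant copy lies in $M$. We use two choices.

(a) $R$ is the hyperfinite II$_1$ factor, $M=L(\mathbb F_2)$ and $C=R$. We can arrange $C\subset M$ because $M$ contains a copy of $R$ and all embeddings $R\to R^\omega$ are unitarily conjugate.

(b) Let $M_0$ be a free Araki–Woods factor of type III$_\lambda$. It is full [S] and QWEP [N]. Hence it embeds with expectation in $R_0^\omega$, where $R_0$ is the injective III$_1$ factor [AHW]. Put
$$R=R_0\bar\otimes B(\ell^2),\qquad M=M_0\bar\otimes B(\ell^2)\subset R_0^\omega\bar\otimes B(\ell^2)=R^\omega,\qquad C=1\otimes B(\ell^2).$$

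Let $W\subset\mathcal N$ be the preimage of $M$. It is an extension of $M$ by $\mathcal I$, so it is pure by (F1). In case (a) it is stably finite. In case (b) it is purely infinite, since that property has the same permanence properties [KR].

**A representation of $W\otimes W^{\rm op}$.** The bimodule $L^2(M)$ is contained in $L^2(R^\omega)$. The latter is a subspace of the Hilbert space ultrapower of $L^2(R)$, on which $\mathcal N$ acts coordinatewise on both sides [AH, §3]. Since $R$ is semidiscrete [C], the action of $R\odot R^{\rm op}$ on $L^2(R)$ is continuous for the minimal norm. We therefore obtain a representation
$$\Lambda:W\otimes W^{\rm op}\to B(L^2(M)).$$

**A simple subalgebra of $W$.** Choose nonzero projections $p_1<p_2<\cdots$ in $C$ with supremum $1$. Put $r_n=p_{n+1}-p_n$, and in case (b) take each $r_n$ infinite. Let $W_n=p_nWp_n$.

There is a unital $*$-homomorphism $\rho_n:W_n\to r_nCr_n$ sending every nonzero element to a full element of $p_{n+1}Cp_{n+1}$. In (a), embed $\ell^\infty(p_nRp_n)$ in $r_nRr_n$. In (b), take an infinite multiple of a faithful representation on a separable Hilbert space. Define
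$$\theta_n(w)=w+\rho_n(w)\in W_{n+1},\qquad \Theta_n(w)=w+\sum_{j\ge n}\rho_j(\theta_{j-1}\cdots\theta_n(w))\in W.$$
The orthogonal sum converges strongly in $C$. The $\Theta_n$ are unital embeddings with $\Theta_{n+1}\theta_n=\Theta_n$. Hence
$$A=\overline{\textstyle\bigcup_n\Theta_n(W_n)}\cong\varinjlim(W_n,\theta_n)$$
is simple, unital and pure. In case (b) it is purely infinite. Put $B=W^{\rm op}$.

**A compact operator.** Write $p=p_1$ and $M_1=pMp$. For $z\in W_1\otimes W_1^{\rm op}$, the operator $\Lambda((\Theta_1\otimes\mathrm{id})z)$ is $\pi_1(z)\oplus\pi_2(z)\oplus0$ with respect to
$$pL^2(M)p\ \oplus\ (1-p)L^2(M)p\ \oplus\ L^2(M)(1-p).$$
The image of $\pi_1$ is $C^*(M_1,M_1')\subset B(L^2(M_1))$. It contains the compact operators because $M_1$ is full, by the theorems of Connes [C] and Marrakchi [M].

In $\pi_2$, the left action factors through a normal representation of the semidiscrete algebra $(1-p)C(1-p)$. So $\pi_2$ factors through $W_1\otimes M_1^{\rm op}$ [EL].

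The representation $\pi_1$ does not factor in this way. If it did, Arveson's theorem would extend it from $W_1\otimes M_1'$ to $W_1\otimes B(L^2(M_1))$. Restricting to the second factor would give a conditional expectation onto $M_1'$, making $M_1$ injective.

So there is $z$ with $\pi_2(z)=0\ne\pi_1(z)$. Choose $z'$ with $\pi_1(z')$ compact and $\pi_1(zz')\ne0$. Then $\Lambda((\Theta_1\otimes\mathrm{id})(zz'))$ is a nonzero compact operator in $\Lambda(A\otimes B)$.

Over a separable subalgebra, simplicity, pureness and pure infiniteness each need only countably many witnesses. The usual closing-off argument therefore replaces $A$ and $B$ by separable unital subalgebras with the same properties, whose tensor product still contains this element.

A nonzero C\*-algebra of compact operators is not almost divisible. By (F1), $A\otimes B$ is not pure. Neither is $A\otimes C^*(\mathbb F_\infty)$, which surjects onto it. ∎

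## 4. The spare summand

An element or subalgebra is *full over* $K\subset\mathrm{Prim}(A)$ if it is contained in no $P\in K$. The sets
$$K_t=\{P:\|t+P\|\ge1\}\qquad(t\in A)$$
are compact. Suppose a hereditary subalgebra is full over a compact set $K$. By compactness and functional calculus, it contains arbitrarily long finite chains $a_0\lhd a_1\lhd\cdots$ with $\|a_0+P\|=1$ on $K$.

**Lemma 4.1.** *Let $A$ be pure, let $H$ be hereditary and full over a compact set $K$, and let $n\ge1$. There are $h\lhd h'\lhd e$ and $v_0,\dots,v_n$ in $H$ such that $v_i^*v_j=\delta_{ij}e$ and $\|h+P\|=1$ on $K$.*

*Proof.* Take $a\in H_+$ and $\delta>0$ with $(a-\delta)_+$ full over $K$. Almost divisibility gives $[b]$ with $(n+1)[b]\le[a]$ and $[(a-\delta)_+]\le(n+2)[b]$, so $b$ is full over $K$. Choose $h,h',e$ as functions of $b$ vanishing near $0$, and obtain the $v_i$ from (F2). Finally, transport $\mathrm{Her}(e)$ into $H$ by the polar part of $v_0$. ∎

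The next two results adapt the strategy used in [O1] for purely infinite algebras: a graph with four free entries, a scaling element, and a product argument. Step 1 below replaces pure infiniteness. A related shrinking argument appears in [O2].

**Lemma 4.2.** *Let $A$ be pure, let $t,b_1,\dots,b_4\in A$, and let $H$ be hereditary and full over $K_t$. There are contractions $s_1,\dots,s_4\in H$ such that no $P\in K_t$ contains all the $b_i-s_i$.*

*Proof.* Call a tuple *$t$-universal* if it agrees with every tuple of contractions in $H$ modulo some $P\in K_t$. Suppose $(b_1,\dots,b_4)$ is $t$-universal. We use the following observation.

(∗) If $(P_\lambda)$ is a net in $K_c$, then some $P\in K_c$ contains the ideal $\{a:\|a+P_\lambda\|\to0\}$.

This holds because $c$ has norm at least $1$ modulo that ideal. Fix $a_0\lhd a_1\lhd a_2$ in $H$ with $a_0$ full over $K_t$.

*Step 1.* For each $n$, apply Lemma 4.1 in $\mathrm{Her}(a_0)$ and put $c_n=v_0hv_0^*$ and $T_n=\sum_{j<n}v_{j+1}v_j^*$. These are contractions, $c_n$ has norm one on $K_t$, and $T_n^jc_n=v_jhv_0^*$ for $j\le n$.

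Fix contractions $s_3,s_4\in H$. Apply universality to $(c_n,T_n,s_3,s_4)$, and then (∗) with $c=b_1$. We obtain $P\in K_c$ modulo which $b_3=s_3$, $b_4=s_4$ and, with $T=b_2$,
$$c\ge0,\qquad a_1c=c,\qquad a_1T=T,\qquad cT^{*i}T^jc=\delta_{ij}c^2\quad(i,j\ge0).$$
These relations do not involve $s_3,s_4$. Passing to the quotient by them, we may assume that they hold in $A$ and that $(b_3,b_4)$ is $c$-universal.

*Step 2.* Let $J$ be the ideal generated by $c$, with approximate unit $e_\lambda=\sum_{j\ge1}r_j^*c^2r_j$ as in (F7). The contractions $s_\lambda=\sum_{j\ge1}T^jcr_ja_2\in H$ satisfy
$$a_1s_\lambda=s_\lambda,\qquad cs_\lambda=0,\qquad s_\lambda^*s_\lambda=a_2e_\lambda a_2.$$
Fix $s_4$, apply universality to $(s_\lambda,s_4)$, and use (∗). We obtain $P\in K_c$ modulo which $b_4=s_4$ and $s=b_3$ satisfies $a_1s=s$, $cs=0$ and $(s^*s-a_2^2)J=0$. Since $P$ is prime and does not contain $J$, we have $s^*s=a_2^2$ modulo $P$.

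Passing to a quotient again, we may assume that $a_1s=s$, $cs=0$ and $s^*s=a_2^2$, and that $b_4$ is $c$-universal. Now $v=s+(1-a_2^2)^{1/2}$ is an isometry in $1+H$ with $v^*c=0$. So $q=1-vv^*\in H$ is a projection with $qc=c$.

*Step 3.* Let $b=qb_4q$. Apply Lemma 4.1 to $\mathrm{Her}(b^*b)$ and $K_b$ with $n=1$. Put $g=v_0hv_0^*$ and $d=q-v_0v_0^*$, so that $dg=0$ and $dv_1=v_1$. An ideal containing $d$ contains $v_1$, hence $v_0$, hence $q$. So $d$ is full over $K_q$, and some positive contraction $s_4\in C^*(d)$ has norm one on $K_q$.

By universality, $b=s_4$ modulo some $P\in K_c\subset K_q$. Then $P\in K_b$, so $g\notin P$. But $bg\in P$, which is impossible because $g\in\mathrm{Her}(b^*b)$. ∎

For hereditary subalgebras $H_1,H_2$, let $\nu(H_2,x,H_1)$ be the supremum of $\|h_2xh_1\|$ over contractions $h_i\in H_i$.

**Proposition 4.3.** *Let $A$ be pure, and let $H_i$ be hereditary and full over compact sets $K_i$, for $i=1,2$. Given $x\in A$ and $\varepsilon>0$, there are hereditary $H_i'\subset H_i$, full over $K_i$, with $\nu(H_2',x,H_1')<\varepsilon$.*

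*Proof.* We first achieve $\nu<1$ when $\|x\|\le1$. Take a positive contraction $y\in H_2$ of norm one on $K_2$. Apply Lemma 4.1 to $H_1$ and $K_1$ with $n=4$. Put
$$z_0=h'v_0^*x^*y,\qquad z_i=v_i^*x^*y,\qquad X=z_0z_0^*,\qquad b_i=z_iz_0^*g(X)\quad(1\le i\le4),$$
where $g$ is continuous and $g(r)=1/r$ for $r\ge1/50$. Apply Lemma 4.2 with $t=25X$ and $H=\mathrm{Her}((X-1/50)_+)\subset\mathrm{Her}(h')$ to obtain $s_1,\dots,s_4$.

Let $w=(v_0+\sum v_is_i)h$. Then $v_0^*w=h$ and $v_i^*w=s_ih$. In particular, $ww^*\in H_1$ is full over $K_1$. Choose $k'\lhd k$ in $\mathrm{Her}(ww^*)$ with $k'$ full over $K_1$, and put $d=1-xk^2x^*$.

We claim that $ydy$ is full over $K_2$. Suppose it vanishes in an irreducible representation with kernel $P\in K_2$. In that representation $\|kx^*y\xi\|=\|y\xi\|$ for all $\xi$. So $x^*y$ has norm one, and its range lies in the closed range of $w$. Every $\zeta$ in that closed range satisfies
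$$h'v_0^*\zeta=v_0^*\zeta,\qquad v_i^*\zeta=s_iv_0^*\zeta,\qquad\|\zeta\|\le5\|v_0^*\zeta\|.$$
Hence $z_i=s_iz_0$ and $\|z_0\|\ge1/5$ there. Thus $P\in K_t$, and $b_i=s_iXg(X)=s_i$ modulo $P$. This contradiction proves the claim.

By compactness, $m=(y(d-\delta)y)_+$ is full over $K_2$ for some $\delta\in(0,1)$. Put $H_1'=\mathrm{Her}(k')$ and $H_2'=\mathrm{Her}(ymy)$. Since $my(d-\delta)ym\ge0$, we have $h_2(d-\delta)h_2^*\ge0$ for all $h_2\in H_2'$. Therefore $\nu(H_2',x,H_1')^2\le1-\delta$.

Next, one bound $\theta<1$ works for all such data in $A$. Otherwise take data $(H_{i,n},K_{i,n},x_n)$ for which $\nu\le1-1/n$ cannot be achieved. Choose contractions $a_{i,n}\in H_{i,n}$ of norm one on $K_{i,n}$. Apply the first part in $\ell^\infty(A)$ to the subalgebras $\prod_nH_{i,n}$, the sets $K_{(a_{i,n})_n}$ and the element $(x_n)$. Taking coordinates gives a contradiction.

Finally, suppose $\nu(H_2,x,H_1)\le r$. Choose $a_i'\lhd a_i$ in $H_i$ with $a_i'$ full over $K_i$. Applying the uniform bound to $\mathrm{Her}(a_i')$ and $a_2xa_1/r$ reduces $\nu$ to at most $\theta r$. Iterate. ∎

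For the rest of this section, $A$ is stable and pure, $B$ is exact and $D=A\otimes B$. A class in $\mathrm{Cu}(D)$ is *standard* if it is a finite sum $\sum[a_i\otimes b_i]$ with $a_i,b_i\ge0$.

**Proposition 4.4 (spare summand).** *Let $y'\ll y$ in $\mathrm{Cu}(D)$ and $L\in\mathbb N$.*

1. *There is a standard $s$ with $Ls\le y$ and $y'\le Ms$ for some $M\in\mathbb N$.*
2. *There are a standard $s$ and a class $c$ with $s+c\le y$, $Ly\le(L+1)c$, and $y'\le Ms$ for some $M$.*

*Proof.* (1) Write $y=[d]$ with $y'\le[(d-2\varepsilon)_+]$, and let $K=K_{d/\varepsilon}$.

Fix $P=P_1\otimes B+A\otimes P_2$ in $K$. By (F6), there are positive contractions $a,b$ and $r\in D$ with
$$\|a\otimes b+P\|=1,\qquad\|a\otimes b-r^*dr+P\|<1/4.$$
Conjugate by $(1-u_1)\otimes(1-u_2)$, with $u_i$ from an approximate unit of $P_i$. This lets us assume $\|a\otimes b-r^*dr\|<1/4$. Then $(a-\frac12)_+\otimes(b-\frac12)_+$ is Cuntz below $d$ and is not in $P$.

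Compactness and (F2) now give $a_i'\lhd a_i$, $b_i'\lhd b_i$ and $z_i\in D$, for $1\le i\le m$, and $\delta>0$, such that

- $z_i^*z_i=a_i\otimes b_i$ and $z_iz_i^*\in\mathrm{Her}(d)$;
- $\sum(a_i'-\delta)_+\otimes b_i'$ is full over $K$.

Approximate each $z_i^*z_j$, $i\ne j$, by an algebraic tensor, and apply Proposition 4.3 to each coefficient in turn. This gives $e_i'\lhd e_i$ in $\mathrm{Her}(a_i')$, with $e_i'$ full over $K_{a_i'/\delta}$, such that
$$\|(e_i\otimes1)z_i^*z_j(e_j\otimes1)\|<\frac1{2m}\qquad(i\ne j).$$
For the row $Z=(z_i(e_i\otimes1))_i$, the matrix $Z^*Z$ is within $1/2$ of $\bigoplus e_i^2\otimes b_i$. Hence $\sum[e_i'\otimes b_i']\le[ZZ^*]\le y$.

By Lemma 4.1, choose $h_i$ full over $K_{a_i'/\delta}$ with $L[h_i]\le[e_i']$. Then $s=\sum[h_i\otimes b_i']$ satisfies $Ls\le y$. The ideal generated by $h_i$ contains $(a_i'-\delta)_+$, so the ideal generated by $s$ contains $(d-\varepsilon)_+$. Thus $y'\le Ms$ for some $M$.

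(2) By (1), there is a standard $s_0$ with $(L+1)s_0\le y$ and $y'\ll Ms_0$. Cutting down both tensor factors gives standard classes $s\ll s_1\ll s_0$ with $y'\le Ms$. Apply (F4) to $s_1+Ls_0\le y$. We get $c\ge Ls_1$ with $s+c\le y\le s_1+c$, and so $Ly\le(L+1)c$. ∎

**Proof of Theorem C.** We may stabilize $A$. Let $X$ be compact and metrizable. By Proposition 4.4(1) with $L=2$ and (F2), each $\mathrm{Her}(d)\subset C(X,A)$ contains a square-zero element whose ideal contains any prescribed $(d-\varepsilon)_+$. This is the Global Glimm Property. For pure $A$, Seth and Vilalta prove that $C(X,A)$ is pure if and only if it has this property [SV, §5]. With (F1), the theorem follows for all commutative $B$.

If $B$ is of type I, (F1) gives a largest ideal $I\subset B$ with $A\otimes I$ pure. If $B/I\ne0$, it has a nonzero commutative hereditary subalgebra, generating an ideal $I'/I$. Then $A\otimes I'$ is pure by (F1), a contradiction. Finally, pass to inductive limits. ∎

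## 5. The tracial quotient

Let $A$ be as in Theorem A, and let $H=\mathrm{Her}(g)$ with $g\in A_+$. Functionals on $\mathrm{Cu}(H)$ extend to $\mathrm{Cu}(A)$, so they come from traces, and $\|\tau|_H\|=d_\tau(g)$.

Let $T_H$ be the set of traces on $H$ of norm at most one. Put $\|x\|_2=\sup_{\tau\in T_H}\tau(x^*x)^{1/2}$ and
$$J_H=\{(x_n)\in\ell^\infty(H):\lim\nolimits_\omega\|x_n\|_2=0\},\qquad Q=\ell^\infty(H)/J_H.$$
The limit traces $\lim_\omega\tau_n$, with $\tau_n\in T_H$, form a convex faithful family $T$ on $Q$.

We use the usual diagonal argument in the following form, which we call *saturation*. Consider countably many conditions $\sup_{\tau\in T}\tau(P(x))\le r$ on a tuple $x$ in a fixed ball of $Q$, each $P$ being a self-adjoint $*$-polynomial over $Q$. If any finitely many can be met with arbitrarily small error, then all can be met exactly. Algebraic relations are conditions of this kind.

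**Lemma 5.1.**

1. *If $e,f\in M_k(Q)$ are projections and $\tau(e)\le\tau(f)$ for all $\tau\in T$, then $e\precsim f$.*
2. *Let $c\in Q$ be a positive contraction and $\delta\ge0$. There is a projection $q$ with $\tau(q)=\tau((c-\delta)_+)$ for all $\tau\in T$. If $\delta>0$, we can take $q\in\mathrm{Her}(c)$ with $qcq\ge\delta q$.*
3. *If $a\lhd b$ in $Q$, there is a projection $p$ with $a\lhd p\lhd b$.*

*Proof.* (1) Lift to positive contractions $e_n,f_n$, and put $x_n=[(e_n-\frac12)_+]$ and $y_n=[(f_n-\frac12)_+]$. Since $|1_{(1/2,1]}(t)-t|\le2t(1-t)$ on $[0,1]$, there are positive $\varepsilon_n\to_\omega0$ with
$$d_\tau(x_n)\le d_\tau(y_n)+\varepsilon_nd_\tau(g)$$
for all traces on $H$. For unbounded traces this is trivial. Also $x_n\le k[g]$, so (F3) gives $x_n\le y_n+2\varepsilon_n[g]$.

Let $\phi(t)=(3t-2)_+$. By (F2), $\phi(e_n)=v_n^*v_n+r_n$, where $v_nv_n^*\in\mathrm{Her}((f_n-\frac12)_+)$, $r_n\ge0$ and $\tau(r_n)\le2\varepsilon_n$ on $T_H$. Then $v=(v_n)$ satisfies $v^*v=e$ and $fv=v$.

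(2) Lift $c$ to positive contractions $c_n$. Fix $n\ge2$, and put $a=(c_n-\delta)_+$ and $x_j=[(a-j/n)_+]$. For $1\le j<n$, choose $z_j'\ll z_j$ with $nz_j\le x_j$ and $x_{j+1}\le(n+1)z_j'$.

Almost unperforation gives $\sum z_j\le[a]$. So there are $q'\lhd q_n$ in $\mathrm{Her}(a)$ with $\sum z_j'\le[q']$ and $[q_n]\le\sum z_j$. Comparing Riemann sums gives
$$\tau(a)-3/n\le\tau(q_n^2)\le\tau(q_n)\le\tau(a)\qquad(\tau\in T_H).$$
Take $q=(q_n)$.

(3) Fix $\delta\in(0,1)$ and put $p_0=0$. Given a projection $p_k\lhd b$, apply (2) to $c_k=(1-p_k)a(1-p_k)\lhd b$, and put $p_{k+1}=p_k+q$. Then
$$\tau(c_{k+1})=\tau(c_k)-\tau(qc_kq)\le\tau(c_k)-\delta(\tau(c_k)-\delta).$$
So $\sup_T\tau(c_k)\le2\delta$ for large $k$. Now use saturation. ∎

Thus $Q$ has real rank zero. Separable subsets of $Q$ have local units, so $Q$ is the directed union of its unital corners.

Fix a nonzero unital corner $N$, with tracial state space $T(N)$, and write $\hat a(\tau)=\tau(a)$. The normalized restrictions of members of $T$ are dense in $T(N)$. To see this, let $a\in N$ be self-adjoint with $\tau(a)\ge0$ on $T$. Approximate $a+\varepsilon$ within $\varepsilon$ by a rational combination of projections. Lemma 5.1(1) then gives $\hat a\ge-2\varepsilon$ on $T(N)$, and Hahn–Banach gives density.

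Every continuous affine function $T(N)\to[0,1]$ is a uniform limit of functions $\hat a$ with $0\le a\le1$ [CP]. By saturation and Lemma 5.1(2), it equals $\hat q$ for a projection $q\in N$. With Lemma 5.1(1), we obtain:

**(5.2)** If $e\in N$ is a projection and $f_1,\dots,f_r\ge0$ are continuous affine functions with $\sum f_i\le\hat e$, then $e$ has orthogonal subprojections $e_i$ with $\hat e_i=f_i$.

## 6. Semicircular elements

We construct elements of $N$ that behave like operator-valued semicircular elements for all traces at once. The tools are Popa's incremental patching [P] and a free central limit argument.

**Lemma 6.1.** *Let $p\in N$ be a projection, $F\subset N$ finite and $\varepsilon>0$. There are $\sigma_1,\dots,\sigma_r\in T(N)$, continuous affine functions $g_s\ge0$ with $\sum g_s=1$, and a self-adjoint contraction $x\in pNp$ such that the following hold within $\varepsilon$, for all $\tau\in T(N)$ and $w,w'\in F$:*
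$$\tau(w)\approx\sum_sg_s(\tau)\sigma_s(w),\qquad\tau(xw)\approx0,$$
$$\tau(xwxw')\approx\sum_sg_s(\tau)\frac{\sigma_s(pwp)\,\sigma_s(pw'p)}{\sigma_s(p)}.$$
*Fractions with $\sigma_s(p)=0$ are read as $0$.*

*Proof.* Assume $F=F^*$. Using real rank zero in successive corners, write $p=p_1+\dots+p_n$ with $\|p_iwp_i-\varphi_i(w)p_i\|\le\varepsilon_1$ for $w\in F$, where the $\varphi_i(w)$ are scalars.

The group $\mathrm{Aff}(T(N))$ is a dimension group, hence a direct limit of simplicial groups with order unit [G]. So $T(N)$ is an inverse limit of finite-dimensional simplices. Far enough out in this system, the values of each vertex on $F\cup\{p_i\}$ are within $\varepsilon_2$ of those of some $\sigma_s\in T(N)$. Let the $g_s$ be the barycentric coordinates. This gives the first estimate, within $\varepsilon_2$, on $F\cup\{p_i\}$.

Put $m_{ij}=\sum_sg_s\,\sigma_s(p_i)\sigma_s(p_j)/\sigma_s(p)$. Then $\sum_jm_{ij}\le\hat p_i+\varepsilon_2$. Riesz decomposition gives $m_{ij}'\ge0$ with $m_{ij}-\varepsilon_2\le m_{ij}'\le m_{ij}$ and $\sum_jm_{ij}'\le\hat p_i$. Riesz interpolation gives $\tilde m_{ij}=\tilde m_{ji}$ with
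$$0,\ m_{ij}-\varepsilon_2\ \le\ \tilde m_{ij}\ \le\ m_{ij}',\ m_{ji}'.$$
By (5.2), there are $2n^2$ pairwise orthogonal projections $e_{ij}\le p_i$ and $f_{ij}\le p_j$ with $\hat e_{ij}=\hat f_{ij}=\tilde m_{ij}/2$.

Let $M=|F|+|F|^2$ and $L>M$. Split each $e_{ij}$ into $L$ equivalent pieces and discard $M$ of them. List all remaining pieces as $e_1,e_2,\dots$.

We choose partial isometries $v_\alpha$ inductively. If $e_\alpha$ is a piece of $e_{ij}$, then $v_\alpha$ maps it onto a projection $f_\alpha\le f_{ij}$ orthogonal to the earlier ranges. Writing $y_\beta=v_\beta+v_\beta^*$ and $x_\alpha=\sum_{\beta<\alpha}y_\beta$, we require
$$\|e_\alpha uf_\alpha\|\le\varepsilon_3\qquad\text{for all }u\in G_\alpha=F\cup Fx_\alpha F.$$
This is possible for the following reason. The unused part $f$ of $f_{ij}$ has $\hat f\ge(M+1)\hat e_\alpha$. The element $h=\sum_{u\in G_\alpha}fu^*e_\alpha uf$ has $[h]\le M[e_\alpha]$. Remove from $f$ a projection in $\mathrm{Her}(h)$ that is nearly a unit for $h$, and embed $e_\alpha$ in the rest by Lemma 5.1(1).

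Put $x=\sum y_\alpha$. For $u\in G_\alpha$ we have $|\tau(y_\alpha u)|\le2\varepsilon_3\tau(e_\alpha)$. So $\tau(xw)$ and the sum of the off-diagonal terms of $\tau(xwxw')$ are $O(\varepsilon_3)$. For the diagonal terms,
$$\tau(y_\alpha wy_\alpha w')=\big(\varphi_i(w)\varphi_j(w')+\varphi_j(w)\varphi_i(w')+O(\varepsilon_1+\varepsilon_3)\big)\tau(e_\alpha).$$
Summing, with constants depending only on $F$,
$$\tau(xwxw')=\sum_{i,j}m_{ij}(\tau)\varphi_i(w)\varphi_j(w')+O(\varepsilon_1+n^2\varepsilon_2+\varepsilon_3+M/L).$$
Finally, $|\sum_i\varphi_i(w)\sigma_s(p_i)-\sigma_s(pwp)|\le\varepsilon_1\sigma_s(p)$. Choose $\varepsilon_1$ first, and then $\varepsilon_2,\varepsilon_3$ and $L$. ∎

**Proposition 6.2.** *Let $S\subset N$ be a separable unital subalgebra, and let $p_1,\dots,p_m\in S$ be nonzero projections. Let $\mathcal T$ be the universal unital C\*-algebra generated by $S$ and elements $\ell_1,\dots,\ell_m$ with*
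$$\ell_k=p_k\ell_kp_k,\qquad\ell_k^*\ell_k=p_k,\qquad\ell_j^*S\ell_k=0\quad(j\ne k).$$
*Then the inclusion $S\to N$ extends to a $*$-homomorphism on $\mathcal S=C^*(S,\ell_k+\ell_k^*:k\le m)\subset\mathcal T$.*

*Proof.* **Models.** A *model at time* $t\in[0,1]^m$ consists of:

- a unital representation of $S$ on a Hilbert space $\mathcal H$;
- operators $\ell_k$ satisfying the relations above, except that $\ell_k^*\ell_k=t_kp_k$;
- a unit vector $\xi$ with $\ell_k^*S\xi=0$ and $p_k\xi\ne0$ for all $k$.

For a word $W$ in elements of $S$ and variables $X_1,\dots,X_m$, put $\rho(W)=\langle W(\ell+\ell^*)\xi,\xi\rangle$. Taking direct sums shows that, at a fixed time, these functionals form a convex set.

Fix $k$ and write $p=p_k$. For a functional $\mu$ on words, define
$$\Gamma_W(\mu)=\sum_{W=W_1X_kW_2X_kW_3}\frac{\mu(W_1pW_3)\,\mu(pW_2p)}{\mu(p)}.$$
We can advance $t_k$ by $\delta$ as follows. Let the old operators act on the first factor of $\bigoplus_{r\ge0}\mathcal H\otimes(p\mathcal H)^{\otimes r}$. With $\zeta=p\xi/\|p\xi\|$, define
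$$\lambda(\eta_0\otimes\eta_1\otimes\cdots)=\zeta\otimes p\eta_0\otimes\eta_1\otimes\cdots.$$
Then $\lambda^*\mathcal H=0$, $\ell_j^*S\lambda=0$ for all $j$, and $\lambda^*y\lambda=\langle y\zeta,\zeta\rangle p$ for every old operator $y$. Replacing $\ell_k$ by $\ell_k+\sqrt\delta\,\lambda$ gives a model at the advanced time, with functional
$$\rho'(W)=\rho(W)+\delta\,\Gamma_W(\rho)+O(\delta^{3/2}).\tag{6.3}$$

**The construction in $N$.** Fix a finite set $\mathcal W$ of words of degree at most $d$ in the variables. Enlarge it so that it contains each $p_k$, and contains $W_1p_kW_3$ and $p_kW_2p_k$ whenever it contains $W_1X_kW_2X_kW_3$. Let $\delta=1/n$. Constants below do not depend on $n$.

We perform $mn$ steps, $n$ for each index $k$. At every stage we have self-adjoint elements $X_k\in N$ and a model functional $\rho_\tau$ for each $\tau\in T(N)$. Initially $X_k=0$ and $t=0$. The initial $\rho_\tau$ is given by the state $(1-\delta)\tau+\delta\tau_0$ on $S$, where $\tau_0(p_k)>0$ for all $k$.

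In a step with index $k$, apply Lemma 6.1 with $p=p_k$ and $\varepsilon=\delta^2$. Let $F$ contain $X_k^{4d-1}$ and the current values of all products of two subwords, possibly empty, of words in $\mathcal W$. Replace $X_k$ by $X_k+\sqrt\delta\,x$, and $\rho_\tau$ by $\sum_sg_s(\tau)\rho_{\sigma_s}'$.

In the expansion of $\tau((X_k+\sqrt\delta x)^{4d})$, the term linear in $x$ is $O(\delta^2)$. By Hölder's inequality, $1+\tau(X_k^{4d})$ therefore grows by a factor at most $1+C\delta$ per step. So all words involved of degree at most $d$ have uniformly bounded $L^4(\tau)$-norms throughout. Expanding $W\in\mathcal W$ and using Lemma 6.1 now gives
$$\tau(W(X^{\rm new}))=\sum_sg_s(\tau)\big(\sigma_s(W)+\delta\,\Gamma_W(\sigma_s)\big)+O(\delta^{3/2}),\tag{6.4}$$
where words on the right are evaluated at the old $X$.

**The error.** Let $E_j$ be the supremum of $|\tau(W(X))-\rho_\tau(W)|$ over all stages, all $\tau$, and all $W\in\mathcal W$ of degree at most $j$. By (6.3) and (6.4), $E_0$ and $E_1$ are $O(\sqrt\delta)$.

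Let $W$ have degree at most $j$, and suppose $E=E_{j-2}\le1/8$. Consider a summand $ab/c$ of $\Gamma_W(\sigma)$, where $c=\sigma(p)$, and the corresponding summand $a'b'/c'$ of $\Gamma_W(\rho_\sigma)$.

- If $c\ge E^{1/3}$, the two differ by $O(E/c^2)=O(E^{1/3})$.
- If $c<E^{1/3}$, Hölder's inequality gives $|a|,|b|\le Cc^{3/4}$. Also $|b'|\le Cc'$, because model operators are uniformly bounded. So both summands are $O(E^{1/6})$.

Summing over the steps gives $E_j\le C(\sqrt\delta+E_{j-2}^{1/6})$. By induction on $j$, we get $E_d\to0$ as $n\to\infty$.

**Conclusion.** At the final time, each $\rho_\tau$ comes from a state on $\mathcal T$. So for finitely many polynomials $P$ and integers $r$, the inequalities
$$\tau\big((P(X)^*P(X))^r\big)\le\|P(\ell+\ell^*)\|_{\mathcal T}^{2r}\qquad(\tau\in T(N))\tag{6.5}$$
can be met with arbitrarily small error.

We may also require $\|X_k\|\le3$. To arrange this, include the conditions $\tau(X_k^{2q})\le2^{2q}+1$ for a large $q$, and truncate $X_k$ to $[-3,3]$. For fixed $j$, the change has $j$-th absolute moment at most $3^{j-2q}(2^{2q}+1)$, which tends to $0$ as $q\to\infty$.

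By saturation, (6.5) can be met exactly for all $\tau\in T$, all $r$ and a countable dense set of polynomials. Since $T$ is faithful, $\|P(X)\|\le\|P(\ell+\ell^*)\|_{\mathcal T}$ for all $P$. ∎

## 7. The algebra $Q\otimes B$ is pure

**Proposition 7.1.** *If $B$ is exact, then $Q\otimes B$ is pure.*

By (F1), it suffices to treat $D=N\otimes B$ with $B$ stable. We need two preparations.

*Localization.* Let $f\in D_+$, and let $e$ be a positive element of the ideal generated by $f$. By (F6), real rank zero and (F2), that ideal is generated by elements $p\otimes b'$ of the following kind: $p$ is a projection, $b'\lhd b$, and $p\otimes b$ is a finite sum $\sum y_l^*y_l$ with $y_l\in\overline{fD}$.

By (F7), there are finitely many such triples $(p_i,b_i',b_i)$ and elements $r_i\in D(p_i\otimes b_i')$ with $\sum r_ir_i^*\le1$ such that, for $d_i=e^{1/2}r_i$, the sum $\sum d_id_i^*\le e$ is as close to $e$ as we wish. Write
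$$k_i=d_i^*d_i\in p_iNp_i\otimes\mathrm{Her}(b_i').$$

*Pinching.* Take finitely many positive elements $k\in pNp\otimes B$ and a tolerance $\eta'>0$. Approximate them by algebraic tensors and use real rank zero. This gives a partition $p=\sum p_j$ into nonzero projections such that
$$\|(p_j\otimes1)k(p_j\otimes1)-p_j\otimes\beta_j(k)\|\le\eta'.$$
Here $\beta_j$ is the slice map of a state supported on $p_j$.

The next lemma uses the idea of Haagerup and Thorbjørnsen [HT] of turning a tracial comparison into a Cuntz comparison by means of (semi)circular coefficients.

**Lemma 7.2.** *Let $\gamma<1$ and $y'\ll y$ in $\mathrm{Cu}(D)$. If $d_\sigma(x)\le\gamma d_\sigma(y')$ for all traces $\sigma$ on $D$, then $x\le y$.*

*Proof.* Choose $f'\lhd f$ with $y'\le[f']$ and $[f]\le y$. It suffices to show $e'\precsim f$ whenever $e'\lhd e$ and $[e]\le x$. In that situation $\sigma(e)\le\gamma\sigma(f)$ for all $\sigma$. Fix $\eta>0$ with
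$$\kappa=\sqrt{1-3\eta}-\sqrt{\gamma+\eta}>0.$$

By (F5), there are $z_l$ with $\sum z_lz_l^*\le\gamma f$ such that $e_1=\sum z_l^*z_l\le e$ is within $\eta$ of $e$. Localize $e_1$ with respect to $f$, so that $\sum d_id_i^*$ is within $2\eta$ of $e$.

For each $i$, let $(f_{il})_l$ list the elements $z_lr_i$ together with the elements $\sqrt\delta\,y_{il}$, where $\sum_ly_{il}^*y_{il}=p_i\otimes b_i$. For small $\delta>0$,
$$f_{il}\in\overline{fD},\qquad\sum_lf_{il}^*f_{il}=k_i+\delta\,p_i\otimes b_i,\qquad\sum_{i,l}f_{il}f_{il}^*\le\gamma+\eta.$$

Let $n_0$ bound the number of indices $l$. Pinch $k_i$ and all the $f_{il}^*f_{il}$ with tolerance $\eta'=\delta\eta/n_0$. We obtain partitions $p_i=\sum_jp_{ij}$ and corresponding slices $\beta_{ij}$ and $\beta_{ijl}$, with $\sum_l\beta_{ijl}=\beta_{ij}+\delta b_i$. Put $\alpha_{ij}=\beta_{ij}+\delta1$. Since $b_i\beta_{ij}=\beta_{ij}$,
$$\sum_l\alpha_{ij}^{-1/2}\beta_{ijl}\,\alpha_{ij}^{-1/2}=b_i.\tag{7.3}$$

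Choose a separable unital $S\subset N$ that contains the $p_{ij}$ and is such that $S\otimes B$ contains all the elements of $D$ chosen so far. Apply Proposition 6.2 with one generator $\ell_{ijl}$, supported on $p_{ij}$, for each triple $(i,j,l)$. In $\mathcal T\otimes B$ put
$$F_{ijl}=f_{il}(p_{ij}\otimes\alpha_{ij}^{-1/2}),\qquad V=\sum F_{ijl}\,\ell_{ijl}\,d_i^*,\qquad U=\sum F_{ijl}\,\ell_{ijl}^*\,d_i^*.$$

All cross terms in $V^*V$ and $UU^*$ vanish by the relations of $\mathcal T$. By (7.3),
$$V^*V\ge\sum_{i,j}d_i\big(p_{ij}\otimes(b_i-\eta)\big)d_i^*=(1-\eta)\sum_id_id_i^*\ge e-3\eta.$$
Since $\ell_{ijl}^*k_i\ell_{ijl}\le p_{ij}\otimes\alpha_{ij}$, we also have
$$UU^*\le\sum_{i,l}f_{il}f_{il}^*\le\gamma+\eta.$$

Hence $Z=V+U$ is bounded below by $\kappa$ on the range of $e'$. That is, $e'Z^*Ze'\ge\kappa^2e'^2$. But $Z$ lies in $\mathcal S\otimes B$, and the homomorphism $\mathcal S\otimes B\to D$ given by Proposition 6.2 sends it into $\overline{fD}$. Therefore $e'\precsim f$. ∎

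*Proof of Proposition 7.1.* Suppose $(k+1)x\le ky$ and $x'\ll x$. Then $(k+1)x'\le ky'$ for some $y'\ll y$, so $x'\le y$ by Lemma 7.2. This proves almost unperforation.

For almost divisibility, let $x'\ll x$ and $n\ge1$. Choose $e'\lhd e$ with $x'\le[e']$ and $[e]\ll x$. Choose a rational $\theta$ and $\eta>0$ with
$$n\theta(1+\eta)<1<(n+1)\theta(1-\eta).$$
Localize $e$ with respect to itself, with accuracy $\eta$. For every trace $\sigma$,
$$(1-\eta)d_\sigma(e')\le\sum\sigma(k_i)\le d_\sigma(e).$$
Take $M\ge1$ with $\sum[p_i\otimes b_i]\le M[e]$. Pinch the $k_i$ with a rational tolerance $\eta'\le\eta/(4M)$, and put
$$w'=\sum_{i,j}\Big(3[p_{ij}\otimes b_i']+\sum_{r\ge2}[p_{ij}\otimes(\beta_{ij}-r\eta')_+]\Big),$$
$$w=\sum_{i,j}\Big(3[p_{ij}\otimes b_i]+\sum_{r\ge1}[p_{ij}\otimes(\beta_{ij}-r\eta')_+]\Big).$$
These are finite sums, and $w'\ll w$. Pinching preserves traces, so comparing Riemann sums gives
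$$\sum\sigma(k_i)\le\eta'd_\sigma(w'),\qquad\eta'd_\sigma(w)\le\sum\sigma(k_i)+4\eta'Md_\sigma(e).$$

By (5.2), each $p_{ij}$ splits into any prescribed number of equivalent pieces. Replacing each $p_{ij}$ by the fraction $\theta\eta'$ of itself turns $w'\ll w$ into classes $u'\ll u$ with
$$\theta(1-\eta)d_\sigma(e')\le d_\sigma(u'),\qquad d_\sigma(u)\le\theta(1+\eta)d_\sigma(e).$$
Lemma 7.2 gives $nu\le x$ and $x'\le(n+1)u$. ∎

## 8. Proof of Theorem A

We may assume that $A$ is stable. Put $D=A\otimes B$ and $E=\ell^\infty(A)\otimes B$. We regard $D$ as the constants in $E$, and write $\mathrm{ev}_n:E\to D$ for the coordinate maps.

Given a standard class $s=\sum[a_i\otimes b_i]$, put $H_i=\mathrm{Her}(a_i)$ and $B_i=\mathrm{Her}(b_i)$. Let $I_s$ be the ideal of $E$ generated by the algebras $\ell^\infty(H_i)\otimes B_i$. Let $J_s$ be the ideal generated by the algebras $J_{H_i}\otimes B_i$. Then $s\in\mathrm{Cu}(I_s)$.

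**Claim 1.** *The algebra $I_s/J_s$ is pure.*

Since $B_i$ is exact,
$$(\ell^\infty(H_i)\otimes B_i)/(J_{H_i}\otimes B_i)=(\ell^\infty(H_i)/J_{H_i})\otimes B_i,$$
which is pure by Proposition 7.1. So the image of $\ell^\infty(H_i)\otimes B_i$ in $E/J_s$ is a pure hereditary subalgebra. By (F1), the ideals generated by these images are pure, and so is their sum.

**Claim 2.** *If $w\ll w_1$ in $\mathrm{Cu}(J_s)$ and $L\in\mathbb N$, then $L\,\mathrm{ev}_n(w)\le s$ for $\omega$-almost all $n$.*

The class $w$ is dominated by a finite sum of classes $[(h-\varepsilon)_+\otimes b_i]$, with $h=(h_n)\in(J_{H_i})_+$. For bounded traces $\tau$ on $H_i$,
$$d_\tau((h_n-\varepsilon)_+)\le\varepsilon^{-2}\|h_n\|_2^2\,d_\tau(a_i).$$
For unbounded traces, $d_\tau(a_i)=\infty$. So by (F3), for $\omega$-almost all $n$, $L$ times the sum of the classes $[(h_n-\varepsilon)_+]$ belonging to the index $i$ is at most $[a_i]$. Tensor with $b_i$ and sum over $i$.

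**Almost unperforation.** Suppose $(k+1)x\le ky$ in $\mathrm{Cu}(D)$, and let $x'\ll x_1\ll x_2\ll x$. Choose $y'\ll y$ with $x_2\le ky'$. Proposition 4.4(2) with $L=k+1$ gives a standard $s$ and a class $c$ with
$$s+c\le y,\qquad x_2\le kMs,\qquad(m+1)x\le mc,\quad\text{where }m=k(k+2).$$

Compress a representative of $c$ by an approximate unit of the ideal of $D$ generated by $s$. This gives a class $c_0\le c$ in that ideal with $(m+1)x_1\le mc_0$. By Claim 1, $x_1\le c_0$ modulo $J_s$. By (F4), $x'\le c_0+w$ for some $w\ll w_1$ in $\mathrm{Cu}(J_s)$.

Evaluate at a coordinate given by Claim 2. The spare summand absorbs the error:
$$x'\le c_0+\mathrm{ev}_n(w)\le c+s\le y.$$
Since $x'\ll x$ was arbitrary, $x\le y$.

**Almost divisibility.** Let $x'\ll x_1\ll x_2\ll x$ and $k\ge1$. By Proposition 4.4(1), choose a standard $s\le x$ with $x_2\le Ms$. Take $m$ so large that $j=\lceil(m+1)/(k+1)\rceil$ satisfies $kj(m+1)<m^2$.

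By Claim 1 and (F4), there are $u_1\in\mathrm{Cu}(I_s)$ and $w_1\in\mathrm{Cu}(J_s)$ with $mu_1\le x_2+w_1$ and $x_1\le(m+1)u_1+w_1$. Hence there are $u\ll u_1$ and $w\ll w_1$ with
$$mu\le x+w,\qquad x'\le(m+1)u+w.$$
By Claim 2, choose $n$ with $m(m+1)\,\mathrm{ev}_n(w)\le x$, and put $v=\mathrm{ev}_n(u+w)$. Then $x'\le(m+1)v$ and $m^2v\le(m+1)x$.

Since $kj(m+1)<m^2$, almost unperforation gives $k(jv)\le x$. By the choice of $j$, also $x'\le(k+1)(jv)$. Thus $A\otimes B$ is pure. ∎
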